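\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.54cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\title{Conditional measures and universality\\ for the zeros of Gaussian entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an entire Taylor series with independent complex Gaussian coefficients of arbitrary positive variances, we compute the conditional law of the zeros in a bounded set given the zeros outside it. This law has a closed-form density, and the rigid moments of the zeros are read off from an additive semigroup attached to the variances. For the series with translation invariant zeros we then let the bounded set grow. We prove that the conditional measures converge to the zero process itself, for a deterministic class of boundary conditions that includes almost every sample and also the square lattice. In particular, this zero process is tail trivial.
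\end{abstract}

\noindent\textit{Keywords:} Gaussian entire function, rigidity, conditional measures, universality, tail triviality.

\section{Main results}\label{sec:main}

The object of this article is the zero set of the random entire function
\begin{equation}\label{eq:F}
F(z)=\sum_{n=0}^\infty \xi_n a_n z^n ,
\end{equation}
where the $\xi_n$ are independent with density $\pi^{-1}e^{-|z|^2}$ on $\C$, and the $a_n$ are positive numbers with $a_n^{1/n}\to0$. Nothing else is assumed about the $a_n$. The main example is $a_n=1/\sqrt{n!}$. In that case $F$ is called the \textbf{Gaussian entire function} (GEF), and the law of its zero set is invariant under the isometries of the plane \cite{ST,HKPV}.

Let $B\subset\C$ be a bounded Borel set. We factor $F=PG$, where $P$ is a monic polynomial with all its zeros in $B$ and $G$ has no zeros in $B$, and we put $N=\deg P$. The \textbf{conditional measure} on $B$ is the law of $P$ given the zeros of $F$ outside $B$. To describe it, define
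\begin{equation}\label{eq:Lambda}
\Lambda=\Big\{k\ge1:\ \sum_{n=0}^\infty\Big(\frac{a_{n+k}}{a_n}\Big)^2<\infty\Big\},\qquad \Gamma=\{1,2,\dots\}\setminus\Lambda .
\end{equation}
The set $\Lambda$ is closed under addition, and we call the elements of $\Gamma$ its \textbf{gaps}. For a monic polynomial $q$ with zeros $\zeta_1,\dots,\zeta_N$, we write $s_k(q)=\sum_i\zeta_i^k$ for its moments and $\Res(q,G)=\prod_iG(\zeta_i)$. The \textbf{leaf} through a monic polynomial $p$ is
\[
\cL(p)=\{q \text{ monic}:\ \deg q=\deg p,\ s_k(q)=s_k(p)\text{ for all }k\in\Gamma\}.
\]
Finally, we expand entire functions as $g(z)=\sum_n\wh g(n)a_nz^n$, and we set
\begin{equation}\label{eq:energy}
\cE(g,f)=\lim_{M\to\infty}\sum_{n=0}^M\big(|\wh g(n)|^2-|\wh f(n)|^2\big)
\end{equation}
whenever this limit exists and is finite.

\begin{theorem}[Conditional measures]\label{thm:cond}
For every series \eqref{eq:F} and every bounded Borel set $B$, the following holds almost surely.
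\begin{enumerate}
\item The zeros outside $B$ determine $N$, the moments $s_k(P)$ for $k\in\Gamma$, and the function $G$ up to a constant factor of modulus one.
\item The leaf $\cL(P)$ is a complex affine space of dimension $\max(N-|\Gamma|,0)$, and $\cE(qG,F)$ exists for all $q\in\cL(P)$. The conditional measure on $B$ is
\begin{equation}\label{eq:cond}
\frac1Z\,\mathbf 1\{\text{all zeros of $q$ lie in $B$}\}\,|\Res(q,G)|^2\,e^{-\cE(qG,F)}\,dq ,
\end{equation}
where $dq$ is Lebesgue measure on $\cL(P)$, or a unit mass if $\cL(P)$ is a point, and $Z$ normalizes.
\end{enumerate}
\end{theorem}

Replacing $F$ in \eqref{eq:cond} by $q_0G$ with $q_0\in\cL(P)$ only changes $Z$. So, by the first statement, \eqref{eq:cond} depends only on the zeros outside $B$. The function $G/G(0)$ is an explicit product over these zeros, see \eqref{eq:product}. For the GEF we have $\Gamma=\{1\}$. The zeros in $B$ then lie on the hyperplane $\sum\zeta_i=s_1(P)$, with conditional density proportional to
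\begin{equation}\label{eq:GEFdensity}
\prod_{i<j}|\zeta_i-\zeta_j|^2\ \prod_{i=1}^N|G(\zeta_i)|^2\ \exp\Big(-\cE\Big(G\prod_{i=1}^N(z-\zeta_i),F\Big)\Big),\qquad \zeta\in B^N .
\end{equation}

\begin{corollary}[Rigidity]\label{cor:rigid}
If $\Gamma$ is infinite, the zeros outside $B$ determine all zeros in $B$. If $\Gamma$ is finite and $B$ has non-empty interior, they determine $s_k(P)$ if and only if $k\in\Gamma$. Every finite set of positive integers whose complement is closed under addition occurs as $\Gamma$.
\end{corollary}

For instance, $\Gamma=\{1,3\}$ occurs. The first and third moments are then rigid, while the second is not.

Our second theorem concerns the GEF and the discs $D_R=\{|z|<R\}$ as $R\to\infty$. Here the boundary condition is deterministic. With $a_n=1/\sqrt{n!}$, we call an entire function $f\not\equiv0$ \textbf{admissible} if both series
\begin{equation}\label{eq:admissible}
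\sum_{n=0}^\infty\frac{|\wh f(n)|^2}{(n+1)^{3/2}},\qquad \kappa=\sum_{n=0}^\infty\frac{\wh f(n+2)\,\overline{\wh f(n)}}{\sqrt{(n+1)(n+2)}}
\end{equation}
converge. This ensures that \eqref{eq:cond} makes sense for $B=D_R$ with $f=PG$ in the place of $F$; see Section~\ref{sub:norms}. We denote by $\mu_{R,f}$ the law of the entire function $qG$ when $q$ is drawn from that measure. On the zeros $z_1,z_2,\dots$ of $f$, ordered by modulus, we impose the growth condition
\begin{equation}\label{eq:growth}
\lim_{n\to\infty}\frac{|z_n|^2}{n}=1 .
\end{equation}

\begin{theorem}[Universality]\label{thm:univ}
Let $f$ be admissible and satisfy \eqref{eq:growth}. As $R\to\infty$, the measure $\mu_{R,f}$ converges weakly to the law of the GEF, for the topology of locally uniform convergence. Hence its zeros converge in law to those of the GEF.

Moreover, for each $\theta\in(0,1)$, the $\mu_{R,f}$-law of $(\wh g(n))_{0\le n<\lfloor\theta R^2\rfloor}$ is at total variation distance $o(1)$ from that of $(\xi_n)_{0\le n<\lfloor\theta R^2\rfloor}$.
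\end{theorem}

\begin{corollary}\label{cor:tail}
The zero process of the GEF is tail trivial. The law of the GEF is the only probability measure $\lambda$ that is carried by admissible functions satisfying \eqref{eq:growth} and obeys $\int\mu_{R,f}\,\lambda(df)=\lambda$ for all $R$.
\end{corollary}

\begin{remark}
The Weierstrass sigma function of the lattice $\sqrt\pi(\mathbb Z+i\mathbb Z)$ satisfies the hypotheses of Theorem~\ref{thm:univ}. Indeed, its modulus is $O(e^{|z|^2/2})$, and its Taylor series contains only powers $n\equiv1\pmod 4$. The last statement of the theorem fails for $\theta>1$, since the leaf has dimension $(1+o(1))R^2$. We prove Theorem~\ref{thm:univ} for the GEF only, and not for the other series \eqref{eq:F}.
\end{remark}

The article is organized as follows.
\begin{itemize}
\item Section~\ref{sec:motivation} places the results among earlier work on rigid point processes.
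\item Section~\ref{sec:typical} shows that the GEF almost surely satisfies the hypotheses of Theorem~\ref{thm:univ}.
\item Section~\ref{sec:cond} proves Theorem~\ref{thm:cond} and Corollary~\ref{cor:rigid}.
\item Section~\ref{sec:univ} proves Theorem~\ref{thm:univ} and Corollary~\ref{cor:tail}, apart from an a priori estimate that is postponed to Section~\ref{sec:apriori}.
\end{itemize}

\section{Motivation}\label{sec:motivation}

Molag and Stevens \cite{MS} organize the study of rigidity around three problems for a given point process:
\begin{enumerate}
\item Decide what the configuration outside a bounded set determines about the one inside.
\item Find a formula for the conditional measure.
\item Identify the limit of the conditional measures as the set exhausts the space.
\end{enumerate}
For large classes of determinantal processes, the second problem was solved in \cite{Buf,BQ}. The third was solved under deterministic growth conditions by Kuijlaars and Mi\~na-D\'iaz \cite{KM} for the sine process, and in \cite{MS} for the Bessel process. Its almost sure form amounts to tail triviality, which holds for determinantal processes with Hermitian kernels \cite{BQS}. For log-gases, the conditional measures of $\mathrm{Sine}_\beta$ were found in \cite{DHLM}, and uniqueness and tail triviality are the subject of \cite{As,AS}. See \cite{BL} for the planar Coulomb gas. All these works rely on a determinantal structure or a pair interaction.

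The zeros of the GEF have neither, although they are one of the two examples in which Ghosh and Peres \cite{GP} discovered rigidity. They proved that $N$ and $s_1(P)$ are rigid, and that the conditional measure is equivalent to Lebesgue measure on the remaining hyperplane. Ghosh \cite{Gh} bounded its density above and below by multiples of the squared Vandermonde determinant. For $a_n=(n!)^{-\alpha/2}$, Ghosh and Krishnapur \cite{GK} showed that the moments of order at most $1/\alpha$ are rigid. Gangopadhyay, Ghosh and Tan \cite{GGT} showed that this is sharp and extended the two-sided bounds. Kiro and Nishry \cite{KN} proved that all zeros are determined when $F$ has infinite order and its covariance is regular in the sense of Hayman. To our knowledge, no formula for the conditional measure was known for any of these processes, and the third problem was open.

Theorem~\ref{thm:cond} solves the first two problems for all series \eqref{eq:F}. For $a_n=(n!)^{-\alpha/2}$ it gives $\Gamma=\{k:k\le1/\alpha\}$. It also shows that no regularity is needed in the case of infinite order. Indeed, if $k\in\Lambda$, the inequality between arithmetic and geometric means gives $a_{n+jk}\le a_n(C/j)^{j/2}$, so $F$ has order at most $2k$. Theorem~\ref{thm:univ} solves the third problem for the GEF, in the deterministic form of \cite{KM,MS}. It applies to typical samples because of the following fact.

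\begin{proposition}\label{prop:typical}
The GEF is almost surely admissible and satisfies \eqref{eq:growth}.
\end{proposition}

We use neither polynomial approximations of $F$ nor the variance estimates for smooth linear statistics of \cite{GP,GK,KN}. Three ingredients are classical. Lemma~\ref{lem:joint} is a Kac--Rice formula, compare \cite{HKPV}. Lemma~\ref{lem:product} recovers a function from its zeros by Jensen's formula, as Peres and Vir\'ag \cite{PV} did in the disc. Lemma~\ref{lem:equiv} is a triangular case of the change of variables formula for Gaussian measures \cite{Ra}. The main new steps are the symmetric comparison of two samples in Proposition~\ref{prop:two}, and the approximation of monomials inside a leaf in Section~\ref{sec:univ}.

\section{Proof of Proposition \ref{prop:typical}}\label{sec:typical}

Throughout the article, $m_g(r)$ denotes the mean of $\log|g|$ over the circle $|z|=r$.

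\begin{proof}[Proof of Proposition \ref{prop:typical}]
The first series in \eqref{eq:admissible} has finite expectation. The partial sums of the second form a martingale that is bounded in $L^2$.

Each variable $\log|F(z)|-|z|^2/2$ is distributed as $\log|\xi_0|$, so $m_F(r)-r^2/2$ is bounded in $L^2$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely $m_F(r)\sim r^2/2$ along the integers, and then along the reals by monotonicity. By Jensen's formula, $m_F$ is a convex function of $\log r$ whose derivative is the number of zeros in $D_r$. By convexity this number is asymptotic to $r^2$, which is \eqref{eq:growth}.
\end{proof}

\section{Proof of Theorem \ref{thm:cond}}\label{sec:cond}

\subsection{Notation and the geometry of leaves}

Let $\cP_N$ be the space of polynomials of degree less than $N$. Let $\cM_N=z^N+\cP_N$, with Lebesgue measure in the coefficients. We abbreviate $w_{n,k}=a_{n+k}/a_n$, so that
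\begin{equation}\label{eq:cocycle}
w_{n,k+l}=w_{n,k}\,w_{n+k,l}.
\end{equation}
This shows that $\Lambda$ is closed under addition. Recall that such a set of positive integers either has finite complement or consists of multiples of some $d\ge2$.

For $p\in\cM_N$ and $Q\in\cP_N$ we expand at infinity, and define
\[
\frac Qp=\sum_{k\ge1}c_kz^{-k},\qquad x_n(Q/p)=\sum_{k\ge1}|c_k|^2w_{n,k}^2 .
\]
The $c_k$ grow at most exponentially, so $x_n$ is finite. Multiplying Laurent series on a large circle gives, for every entire $G$,
\begin{equation}\label{eq:triangular}
\wh{QG}(n)=\sum_{k\ge1}c_k\,w_{n,k}\,\wh{pG}(n+k).
\end{equation}
Suppose that $\Gamma$ is finite. Put $W_k^2=\sum_nw_{n,k}^2$ and fix $l\in\Lambda$. For large $k$, \eqref{eq:cocycle} gives $W_{k+l}\le W_k\sup_{n\ge k}w_{n,l}=o(W_k)$. Hence $W_k^{1/k}\to0$, and therefore
\begin{equation}\label{eq:summable}
\sum_{n\ge0}\ \sum_{k\in\Lambda}|c_k|^2w_{n,k}^2<\infty\qquad\text{if $\Gamma$ is finite.}
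\end{equation}

\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item[(a)] We have $p+Q\in\cL(p)$ if and only if $c_k=0$ for all $k\in\Gamma$.
\item[(b)] For almost every $p\in\cM_N$ the following holds: if $d\ge2$ and $c_k=0$ whenever $d\nmid k$, then $Q=0$.
\item[(c)] For almost every $p\in\cM_N$, the leaf $\cL(p)$ is affine of dimension $\max(N-|\Gamma|,0)$.
\item[(d)] If $N>|\Gamma|$, Lebesgue measure on $\cM_N$ disintegrates into multiples of the Lebesgue measures on the leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
The formal series $\sum_{k\in\Lambda}b_kz^{-k}$ form an algebra $\mathfrak a$, and $\exp\mathfrak a=1+\mathfrak a$. Since
\[
\log(q/p)=-\sum_{k\ge1}\frac{s_k(q)-s_k(p)}{k}\,z^{-k},
\]
we obtain (a). In particular, leaves are affine.

In (b), the poles of $Q/p$ form a set of zeros of $p$ that is invariant under multiplication by $e^{2\pi i/d}$. For almost every $p$ such a set must be empty, and then $Q=0$. This also proves (c) when $\Gamma$ is infinite.

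Let $\Gamma$ be finite and $\Phi=(s_k)_{k\in\Gamma}$. The derivative of $s_k$ at $q$ in the direction $Q$ is $-k$ times the coefficient of $z^{-k}$ in $Q/q$. By (a), $\cL(p)=p+\ker D\Phi(p)$. In terms of the zeros, the Jacobian matrix of $\Phi$ is $(k\zeta_i^{k-1})$, whose maximal minors are non-zero polynomials. This gives (c).

If $q\in\cL(p)$, then $Q/q=(Q/p)(p/q)$ with $p/q\in1+\mathfrak a$. Multiplication by $p/q$ preserves $\mathfrak a$, and it acts on the coefficients with index in $\Gamma$ by a triangular matrix with unit diagonal. Thus $D\Phi(q)=U\,D\Phi(p)$ with $\det U=1$. So $\det(D\Phi\,D\Phi^*)$ is constant on each leaf, and (d) follows from the coarea formula.
\end{proof}

\subsection{The joint law of the two factors}

For $p\in\cM_N$, let $G_p$ be the quotient of $F$ by $p$, that is, the entire function with $F-pG_p\in\cP_N$. It depends only on $p$ and $(\xi_n)_{n\ge N}$. We denote its law by $\nu_p$. Under $\nu_p$, the coefficients $\wh{pG}(n)$ with $n\ge N$ are independent standard complex Gaussians, and they determine $G$.

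\begin{lemma}\label{lem:joint}
On the event $\deg P=N$, the law of $(P,G)$ is a constant multiple of
\begin{equation}\label{eq:joint}
|\Res(p,G)|^2\exp\Big(-\sum_{n<N}|\wh{pG}(n)|^2\Big)\,\nu_p(dG)\,dp,
\end{equation}
restricted to the pairs for which all zeros of $p$, and no zeros of $G$, lie in $B$.
\end{lemma}

\begin{proof}
Write $F=F_<+F_\ge$ with $F_<\in\cP_N$ and $F_\ge=O(z^N)$, and fix $F_\ge$. Then $p$ divides $F$ exactly when $F_<=T(p)$, where $T(p)=pG_p-F_\ge$. The map $T:\cM_N\to\cP_N$ is holomorphic, by Cauchy's formula for $G_p$. Its derivative in the direction $Q$ is congruent to $QG_p$ modulo $p$, so it is the remainder of $QG_p$. Multiplication by $G_p$ modulo $p$ has determinant $\Res(p,G_p)$. The lemma now follows from the area formula for $T$ and the Gaussian density of $F_<$.
\end{proof}

In particular, $P$ has a density. A property that holds $\nu_p$-almost surely for every $p$ therefore holds almost surely for $(P,G)$.

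\begin{lemma}\label{lem:sums}
Fix $p\in\cM_N$ and numbers $u_n\ge0$. For $\nu_p$-almost every $G$, the following holds simultaneously for all $Q\in\cP_N$, with $\xi_n=\wh{pG}(n)$ and $\delta_n=\wh{QG}(n)$.
\begin{enumerate}
\item[(a)] $\sum u_n|\delta_n|^2<\infty$ if and only if $\sum u_nx_n(Q/p)<\infty$.
\item[(b)] If $\sum u_n^2x_n(Q/p)<\infty$, then $\sum u_n\overline{\xi_n}\delta_n$ converges.
\end{enumerate}
\end{lemma}

\begin{proof}
We may restrict all sums to $n\ge N$. By \eqref{eq:triangular}, $\delta_n$ is a centred Gaussian variable of variance $x_n$ that depends only on $(\xi_j)_{j>n}$.

(a) The $Q$ with $\sum u_n|\delta_n|^2<\infty$ form a random linear subspace of $\cP_N$ that is measurable with respect to the tail of $(\xi_j)$. By Kolmogorov's zero-one law it is almost surely equal to a fixed subspace. For a fixed $Q$, a sum of squares of jointly Gaussian centred variables is almost surely finite if and only if its expectation is finite. This identifies the subspace.

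(b) The $Q$ with $\sum u_n^2x_n<\infty$ form a deterministic subspace, so it suffices to treat the elements of a basis. For such a $Q$, the terms $u_n\overline{\xi_n}\delta_n$ are orthogonal with variances $u_n^2x_n$. The $L^2$ tails $\sum_{n>M}u_n\overline{\xi_n}\delta_n$ form a reverse martingale for the $\sigma$-fields generated by $(\xi_j)_{j>M}$. They therefore converge almost surely, and so do the partial sums.
\end{proof}

\subsection{The rigid quantities}

Let $\sigma(r)^2=\sum a_n^2r^{2n}$. In the next lemma, $z$ is a free variable and $\zeta$ runs over the zeros of $F$ in $D_r\setminus B$.

\begin{lemma}\label{lem:product}
Almost surely, as $r\to\infty$ along the sequence $e^{j^2}$,
\begin{equation}\label{eq:product}
\frac{G(z)}{G(0)}=\lim\prod_\zeta\frac{1-z/\zeta}{1-z\bar\zeta/r^2},\qquad
N=\lim\frac{\log\sigma(r)-\sum_\zeta\log(r/|\zeta|)}{\log r}.
\end{equation}
\end{lemma}

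\begin{proof}
Let $Y_r$ be the mean of $\big|\log|F|-\log\sigma(r)\big|$ over $|z|=r$. Since $F(z)/\sigma(|z|)$ is standard Gaussian, $\E Y_r$ is a finite constant. By the Borel--Cantelli lemma, $Y_r=o(\log r)$ along our sequence. On $|z|=r$ we have $\log|G|=\log|F|-N\log r+o(1)$. Jensen's formula for $G$ now gives the second limit.

By the Poisson--Jensen formula, $G(z)/G(0)$ equals the product in \eqref{eq:product} times the exponential of
\[
\frac1{2\pi}\int_0^{2\pi}\frac{2z}{re^{i\varphi}-z}\log|G(re^{i\varphi})|\,d\varphi .
\]
The kernel has mean zero, so we may subtract the constant $\log\sigma(r)-N\log r$ from $\log|G|$. For fixed $z$ the integral is then $O((1+Y_r)/r)$, which tends to zero.
\end{proof}

\begin{proposition}\label{prop:two}
Let $F=PG$ and $\wt F=\wt P\wt G$ be two copies of \eqref{eq:F} on one probability space that have the same zeros outside $B$. Then almost surely $\wt P\in\cL(P)$ and $\wt G=cG$ with $|c|=1$.
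\end{proposition}

\begin{proof}
By Lemma~\ref{lem:product}, $P$ and $\wt P$ have the same degree, and $\wt G=cG$ for some $c\ne0$. Put $Q=\wt P-P$ and $\delta_n=\wh{QG}(n)$, and let $c_k$ and $x_n$ refer to $Q/P$. The normalized coefficients of the two copies are related by
\begin{equation}\label{eq:relation}
\wt\xi_n=c(\xi_n+\delta_n).
\end{equation}

\emph{Step 1.} We claim that for every deterministic sequence $u_n\ge0$, almost surely
\begin{equation}\label{eq:bootstrap}
\sum u_n^2|\delta_n|^2<\infty\quad\Longrightarrow\quad\sum u_n|\delta_n|^2<\infty .
\end{equation}
We have $\wh{Q\wt G}(n)=c\delta_n$. So we can apply Lemma~\ref{lem:sums} both to $(P,G)$ and to $(\wt P,\wt G)$; it does not matter that $Q$ is random. Part (a) with the weights $u_n^2$, followed by part (b), shows that both series
\[
\sum u_n\overline{\xi_n}\,\delta_n,\qquad \sum u_n\overline{\wt\xi_n}\,c\delta_n=|c|^2\sum u_n\big(\overline{\xi_n}\delta_n+|\delta_n|^2\big)
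\]
converge. This proves \eqref{eq:bootstrap}. By Lemma~\ref{lem:sums}(a), we may replace $|\delta_n|^2$ by $x_n$ on either side of \eqref{eq:bootstrap}.

\emph{Step 2.} If $u\in\ell^2$, then $\sum u_n^2|\delta_n|^2<\infty$ almost surely by \eqref{eq:relation}, and hence $\sum u_nx_n<\infty$. Let $\Lambda'=\{k\ge1:\sum_nw_{n,k}^4<\infty\}$. For each $k\notin\Lambda'$ there is a non-negative $u\in\ell^2$ with $\sum_nu_nw_{n,k}^2=\infty$. Since $x_n\ge|c_k|^2w_{n,k}^2$, we conclude that almost surely $c_k=0$ for all $k\notin\Lambda'$.

By \eqref{eq:cocycle}, $\Lambda'+\Lambda'\subset\Lambda\subset\Lambda'$. If the complement of $\Lambda'$ is infinite, Lemma~\ref{lem:leaves}(b) therefore gives $Q=0$. Otherwise $\Gamma$ is finite, and we go on to Step 3.

\emph{Step 3.} Fix a non-empty set $A\subset\Gamma$ and put $y_n=\sum_{k\in A}w_{n,k}^2$, so that $\sum y_n=\infty$. Let $u_n=(1+y_0+\dots+y_n)^{-1}$. By the Abel--Dini theorem, $\sum u_n^2y_n<\infty$ and $\sum u_ny_n=\infty$. On the event $\{k\in\Gamma:c_k\ne0\}=A$, it follows from \eqref{eq:summable} that $\sum u_n^2x_n<\infty$ and $\sum u_nx_n=\infty$. By Step 1 this event has probability zero. There are finitely many sets $A$, so almost surely $c_k=0$ for all $k\in\Gamma$.

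In both cases $\wt P\in\cL(P)$ and $\sum x_n<\infty$, so that $\sum|\delta_n|^2<\infty$. The law of large numbers for $|\xi_n|^2$ and $|\wt\xi_n|^2$, together with \eqref{eq:relation}, gives $|c|=1$.
\end{proof}

\subsection{The density on a leaf}

Let $\cE_N$ be defined as in \eqref{eq:energy}, but with the sum starting at $n=N$.

\begin{lemma}\label{lem:equiv}
Let $\Gamma$ be finite, $p\in\cM_N$ and $q\in\cL(p)$. Then $\nu_q(dG)=e^{-\cE_N(qG,pG)}\,\nu_p(dG)$.
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{lem:sums} with $Q=q-p$. We have $\sum x_n<\infty$ by \eqref{eq:summable}. So that lemma, with $u_n=1$, shows that
\[
\cE_N(qG,pG)=\sum_{n\ge N}\big(|\xi_n+\delta_n|^2-|\xi_n|^2\big)
\]
converges $\nu_p$-almost surely. By symmetry it also converges $\nu_q$-almost surely.

For fixed $(\xi_n)_{n>M}$, the map $(\xi_n)_{n=N}^M\mapsto(\xi_n+\delta_n)_{n=N}^M$ is affine, and its linear part is triangular with unit diagonal. Let $\Psi\ge0$ be a bounded function of finitely many of the coefficients $\wh{qG}(n)=\xi_n+\delta_n$, $n\ge N$. For large $M$, a change of variables gives
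\[
\int\Psi\exp\Big(-\sum_{n=N}^M\big(|\xi_n+\delta_n|^2-|\xi_n|^2\big)\Big)d\nu_p=\int\Psi\,d\nu_q .
\]
By Fatou's lemma, $e^{-\cE_N(qG,pG)}\nu_p\le\nu_q$. Exchanging $p$ and $q$ gives $e^{\cE_N(qG,pG)}\nu_q\le\nu_p$, so equality holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Apply Proposition~\ref{prop:two} to two copies that are conditionally independent given the zeros outside $B$. A random variable that takes the same value on both copies is almost surely a function of those zeros. This proves the first statement.

The dimension of $\cL(P)$ is given by Lemma~\ref{lem:leaves}(c). If $N\le|\Gamma|$, the leaf is a point and nothing more is needed. Let $N>|\Gamma|$. The existence of $\cE(qG,F)$ for all $q\in\cL(P)$ follows from \eqref{eq:summable} and Lemma~\ref{lem:sums}.

Choose measurably a point $p_\cL$ in each leaf $\cL$, and rename the variable $p$ in \eqref{eq:joint} as $q$. By Lemmas~\ref{lem:leaves}(d) and \ref{lem:equiv}, that measure takes the form
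\[
|\Res(q,G)|^2\,e^{-\cE(qG,\,p_\cL G)}\,dq\ \ \omega(d\cL,dG),
\]
where $dq$ is Lebesgue measure on $\cL$, and $\omega$ is a $\sigma$-finite measure that does not involve $q$. Moreover, $\cE(qG,p_\cL G)=\cE(qG,F)+\cE(F,p_\cL G)$. Hence the law of $P$ given $(\cL(P),G)$ is \eqref{eq:cond}.

The pair $(\cL(P),G)$ determines the zeros outside $B$. On the other hand, \eqref{eq:cond} is unchanged when $G$ and $F$ are multiplied by a unimodular constant, so by the first statement it is a function of those zeros. It is therefore also the law of $P$ given the zeros outside $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Only the non-rigidity of $s_k$ for $k\in\Lambda$, and the last statement, remain to be shown. Let $\Gamma$ be finite and $k\in\Lambda$. The law of $F$ has full support in the space of entire functions, so by Hurwitz's theorem $N>|\Gamma|$ with positive probability. On this event, the differentials of $s_j$, $j\in\Gamma\cup\{k\}$, are almost surely linearly independent at $P$. So $s_k$ is a non-constant polynomial on $\cL(P)$, and its conditional law has no atoms.

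Now let $\Gamma_0\subset\{1,\dots,b-1\}$ have additively closed complement $\Lambda_0$ in the positive integers. Let $\chi$ be the indicator function of $\Lambda_0\cup\{0\}$ on $\mathbb Z$, and put
\[
a_n=\exp\Big(-n^2-\sum_{j\ge1}(j+1)^2b^2\,\chi(n-jb)\Big).
\]
For $k\in\Lambda_0$ we have $\chi(\cdot+k)\ge\chi$, so $w_{n,k}\le e^{-2nk}$. For $k\in\Gamma_0$ we have $w_{jb,k}\ge1$ for all $j\ge1$. Hence $\Gamma=\Gamma_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}\label{sec:univ}

The plan is to find a circle inside $D_R$ on which the random function is not too small. Given the zeros outside that circle, we can then translate the function within its leaf by almost exact copies of the monomials. We show that the density changes under these translations nearly as a Gaussian density does.

\subsection{Notation and weighted norms}\label{sub:norms}

From now on $a_n=1/\sqrt{n!}$ and $e_n(z)=a_nz^n$. For $s\in\mathbb R$ and entire $g,h$, put
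\[
\|g\|_s^2=\frac1\pi\int_\C|g|^2(1+|z|^2)^se^{-|z|^2}dA\asymp\sum_n(n+1)^s|\wh g(n)|^2,\qquad \langle g,h\rangle=\sum_n\wh g(n)\overline{\wh h(n)} .
\]
We abbreviate $\|\cdot\|=\|\cdot\|_0$ and $\|\cdot\|_*=\|\cdot\|_{-3/2}$. Then $\|g\|^2=\langle g,g\rangle$, and
\begin{align}
|\langle g,h\rangle|&\le C\|g\|_*\|h\|_{3/2},\label{eq:dual}\\
|g(w)|e^{-|w|^2/2}&\le C_s(1+|w|)^{-s}\|g\|_s,\label{eq:point}\\
\|g/(z-w)\|_*&\le C_0\|g\|_*\qquad\text{if }g(w)=0.\label{eq:divide}
\end{align}
The first bound is the Cauchy--Schwarz inequality. The second is the sub-mean value property of $|g(z)e^{-z\bar w}|^2$ on $|z-w|<1$. For the third, monotonicity of the circular means of $|g(z)e^{-z\bar w}/(z-w)|^2$ bounds the contribution of $|z-w|<1$ by that of $1<|z-w|<2$.

Let $f$ be admissible, and let $f=PG$ be its factorization for $B=D_R$. For $q\in\cL(P)$ write
\begin{equation}\label{eq:h}
h=qG-f=\rho f,\qquad \rho=q/P-1=c_2z^{-2}+O(z^{-3}).
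\end{equation}
Put $f_2=(f(z)-f(0)-f'(0)z)/z^2$ and $h_3=h-c_2f_2$. Since $\|f\|_*<\infty$, the norms $\|h\|$, $\|f_2\|$ and $\|h_3\|_{3/2}$ are finite. With $\kappa$ as in \eqref{eq:admissible}, we obtain
\begin{equation}\label{eq:Eformula}
\cE(qG,f)=\|h\|^2+2\re\big(c_2\kappa+\langle h_3,f\rangle\big).
\end{equation}
This is a continuous function of $q$, so $\mu_{R,f}$ is well defined.

In the rest of the article, $f$ is fixed as in Theorem~\ref{thm:univ}, $R$ is large, and $N=\deg P\sim R^2$. Except in the proof of Corollary~\ref{cor:tail}, $F=qG$ denotes a random function with law $\mu_{R,f}$, and $\zeta_1,\dots,\zeta_N$ are the zeros of $q$. Constants $C$ may depend on $f$ and $\theta$. The following estimate is proved in Section~\ref{sec:apriori}.

\begin{proposition}\label{prop:apriori}
With probability tending to one, $\|F\|_*\le2R^{20}$.
\end{proposition}

\subsection{Choice of a circle}

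\begin{lemma}\label{lem:circle}
Fix $\eta>0$ and $0<t\le1/6$. There is a non-random radius $r\in[(1-2t)R,(1-t)R]$ such that the event
\[
\cA=\Big\{\|F\|_*\le2R^{20},\quad |F(z)|\ge e^{r^2/2-\eta R^2}\text{ for all }|z|=r\Big\}
\]
has probability at least $1-Ct^{1/3}/\eta-o(1)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $v=\log|F|-|z|^2/2$ and $v^-=\max(-v,0)$. We work on the event of Proposition~\ref{prop:apriori}, where $v\le C\log R$ on $D_R$ by \eqref{eq:point}. For $r\le R$, Jensen's formula gives
\[
m_F(r)\ge\log|G(0)|+N\log r=m_f(R)-N\log(R/r),
\]
and $m_f(R)\sim R^2/2$ by \eqref{eq:growth}. We have $\log(1-x)\ge-x-x^2$ for $0\le x\le1/2$. So the mean of $v$ over $|z|=r$ is at least $-18t^2R^2-o(R^2)$ for $(1-3t)R\le r\le R$. For large $R$, the integral of $v^-$ over this annulus is therefore at most $Ct^3R^4$.

Let $\varepsilon=t^{4/3}$ and $|z|=r\in[(1-2t)R,(1-t)R]$. The disc with centre $z$ and radius $\varepsilon R$ lies in the annulus. We apply Jensen's formula on this disc, and use that the circular mean of $\log|F|$ is at least its area mean. This gives
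\[
v^-(z)\le\frac{Ct^3R^2}{\varepsilon^2}+\sum_{i=1}^N\log^+\frac{\varepsilon R}{\big|r-|\zeta_i|\big|}.
\]
The average of the last sum over $r$ is at most $2\varepsilon N/t$. So the average over $r$ of $\max_{|z|=r}v^-$ is at most $Ct^{1/3}R^2$. Fubini's theorem and Markov's inequality complete the proof.
\end{proof}

Fix $\theta\in(0,1)$ and put $M=\lfloor\theta R^2\rfloor$. Choose $t_0\le1/6$ with $\theta'=\theta/(1-2t_0)^2<1$. For $m\le\theta'|z|^2$ we have
\[
|e_m(z)|^2e^{-|z|^2}\le(\theta')^{-m}e^{(\theta'-1)|z|^2}\le e^{-(1-\theta'+\theta'\log\theta')|z|^2}.
\]
Set $\eta=(1-\theta'+\theta'\log\theta')/36$, which lies in $(0,1/36)$. Then
\begin{equation}\label{eq:small}
|e_m(z)|e^{-|z|^2/2}\le e^{-4\eta R^2-\eta|z|^2},\qquad m<M,\quad |z|\ge(1-2t_0)R .
\end{equation}
We fix $t\le t_0$, and take $r$ and $\cA$ from Lemma~\ref{lem:circle}. We write $X\lesssim Y$ for $X\le e^{CR}Y$.

\subsection{Approximating monomials within a leaf}

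Let $F=pg$ be the factorization of $F$ for the disc $D_r$, and let $n=\deg p$. On $\cA$ we have
\[
n\log2\ge m_F(r)-m_F(r/2)\ge\tfrac38r^2-\eta R^2-C\log R,
\]
so $n\ge3$. The space $V=g\,\cP_{n-2}$ depends only on $g$ and $n$. Its elements are $O(|F(z)||z|^{-3})$ at infinity, so they have finite norm $\|\cdot\|_{3/2}$.

\begin{lemma}\label{lem:approx}
On $\cA$, for each $m<M$ there is $k\in V$ with $\|e_m-k\|_{3/2}\lesssim e^{-3\eta R^2}$.
\end{lemma}

\begin{proof}
Write $p=p_1p_2$ with $p_2$ monic of degree two, and put $F_1=p_1g=F/p_2$. By \eqref{eq:divide} we have $\|F_1\|_*\le C\|F\|_*$, and $|F_1|\le4|F|/|z|^2$ for $|z|\ge2R$. Hence $\|F_1\|_{1/2}\lesssim1$.

Let $Q/p_1$, with $Q\in\cP_{n-2}$, be the sum of the principal parts of $e_m/F_1$ in $D_r$, and let $k=Qg$. By Cauchy's formula, for $|z|\ne r$,
\begin{equation}\label{eq:remainder}
e_m-k=F_1J+e_m\mathbf 1_{\{|z|>r\}},\qquad J(z)=\frac1{2\pi i}\oint_{|\zeta|=r}\frac{e_m(\zeta)\,d\zeta}{F_1(\zeta)(\zeta-z)} .
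\end{equation}
On the circle, $|e_m/F_1|\lesssim e^{-3\eta R^2}$ by \eqref{eq:small} and the definition of $\cA$. So $(1+|z|)|J(z)|\lesssim e^{-3\eta R^2}$ in the region $\big||z|-r\big|\ge1$. By \eqref{eq:small} and \eqref{eq:remainder}, this region contributes $\lesssim e^{-3\eta R^2}$ to $\|e_m-k\|_{3/2}$.

The same estimates, together with \eqref{eq:point}, give $|e_m-k|\lesssim e^{r^2/2-3\eta R^2}$ on $|z|=r+1$. By the maximum principle this bound holds on the remaining annulus, where $e^{-|z|^2/2}\lesssim e^{-r^2/2}$.
\end{proof}

Let $\Pi$ map an entire function $h$ to $(\wh h(m))_{m<M}\in\C^M$. Let $k_m$ be the orthogonal projection of $e_m$ onto $V$ for the norm $\|\cdot\|_{3/2}$, and put $Ky=\sum_{m<M}y_mk_m$. When $\Pi K$ is invertible, we set $L=K(\Pi K)^{-1}$. This linear map $L:\C^M\to V$ depends only on $g$ and $n$. By Lemma~\ref{lem:approx} and the bound $M\le R^2$, it is defined on $\cA$, where
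\begin{equation}\label{eq:L}
\Pi Ly=y,\qquad \Big\|Ly-\sum_{m<M}y_me_m\Big\|_{3/2}\lesssim e^{-3\eta R^2}|y| .
\end{equation}

\subsection{Asymptotics of the coefficients}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Condition on the zeros of $F$ outside $D_r$. This fixes $g$, $n$ and $s_1(p)$. Splitting the products in \eqref{eq:GEFdensity} shows that $p$ then has a density on $\cL(p)=p+\cP_{n-1}$ proportional to
\begin{equation}\label{eq:inner}
\mathbf 1\{\text{all zeros of $p$ lie in $D_r$}\}\,|\Res(p,g)|^2\,e^{-\cE(pg,f)} .
\end{equation}
When $L$ is defined, we condition further on $F-L\Pi F$. Now $F$ ranges over a coset of $L\C^M$, which is parametrized by $x=\Pi F$. The density of $x$ is proportional to \eqref{eq:inner}.

Suppose that the coset contains a function $F_0=p_0g$ that belongs to $\cA$. Then $x_0=\Pi F_0$ satisfies $|x_0|\le CM^{3/4}\|F_0\|_*\le R^{22}$. For $|x|\le R^{22}$ put
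\[
k=L(x-x_0),\qquad k'=k-\sum_{m<M}(x-x_0)_me_m,\qquad \psi=k/F_0 .
\]
The point of the coset with parameter $x$ is $F_0+k=pg$, where $p=p_0(1+\psi)$. By \eqref{eq:L} we have $\Pi k'=0$ and $\|k'\|_{3/2}\lesssim e^{-3\eta R^2}$. With \eqref{eq:point} and \eqref{eq:small}, it follows that $|\psi|\lesssim e^{-2\eta R^2}$ on $|z|=r$. We compare the three factors of \eqref{eq:inner} at $x$ and at $x_0$.

First, by Rouch\'e's theorem all zeros of $p$ lie in $D_r$.

Second, $\psi$ is rational, has its poles in $D_r$ and vanishes at infinity. So $\log(1+\psi)$ is holomorphic on $|z|\ge r$ and vanishes at infinity. The argument principle and an integration by parts give
\[
\frac{\Res(p,g)}{\Res(p_0,g)}=\exp\Big(-\frac1{2\pi i}\oint_{|z|=r}\log(1+\psi)\,\frac{dg}{g}\Big)
=\exp\Big(-\frac1{2\pi i}\oint_{|z|=r}\log(1+\psi)\,\frac{dF_0}{F_0}\Big).
\]
In the last step we used that the integral against $dp_0/p_0$ vanishes, as one sees by moving the contour to infinity. On the circle, $|dF_0/dz|\lesssim e^{r^2/2}$ by \eqref{eq:point} and Cauchy's estimate, while $|F_0|\ge e^{r^2/2-\eta R^2}$. The exponent is therefore $\lesssim e^{-\eta R^2}$ in modulus.

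Third, by \eqref{eq:dual},
\[
\cE(F_0+k,F_0)=|x|^2-|x_0|^2+\|k'\|^2+2\re\langle k',F_0\rangle=|x|^2-|x_0|^2+o(1).
\]

So on the ball $|x|\le R^{22}$, the conditional density of $x$ is a constant multiple of $(1+o(1))e^{-|x|^2}$, uniformly over all cosets that meet $\cA$. Let $\gamma_M$ be the standard Gaussian measure on $\C^M$. It gives mass $1-o(1)$ to this ball, so the conditional density there is at most $1+o(1)$ times that of $\gamma_M$. On $\cA$, the vector $\Pi F$ lies in the ball. Hence, uniformly over Borel sets $S\subset\C^M$,
\[
\mathbb P(\Pi F\in S)\le(1+o(1))\gamma_M(S)+\mathbb P(\cA^c)\le\gamma_M(S)+Ct^{1/3}/\eta+o(1).
\]
Since $\eta$ does not depend on $t$, we can let $R\to\infty$ and then $t\to0$. This proves the convergence in total variation.

Finally, on a fixed disc $|z|\le b$ we have
\[
\Big|\sum_{m\ge M}\wh F(m)e_m(z)\Big|\le C\|F\|_*\Big(\sum_{m\ge M}(m+1)^{3/2}\frac{b^{2m}}{m!}\Big)^{1/2},
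\]
which tends to zero in probability by Proposition~\ref{prop:apriori}. So $F$ converges in law to the GEF, and its zeros converge by Hurwitz's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tail}]
Let $F$ be the GEF, and let $\Psi$ be a bounded continuous function of its zero configuration. By Theorem~\ref{thm:cond}, the conditional expectation of $\Psi$ given the zeros outside $D_R$ is $\int\Psi\,d\mu_{R,F}$. This tends to $\E\Psi$ almost surely, by Proposition~\ref{prop:typical} and Theorem~\ref{thm:univ}. By reverse martingale convergence, it also tends to the conditional expectation of $\Psi$ given the tail $\sigma$-field. That $\sigma$-field is therefore trivial.

We showed in Section~\ref{sec:cond} that \eqref{eq:cond} is the law of $P$ given $(\cL(P),G)$, so the law of the GEF has the stated invariance. Conversely, letting $R\to\infty$ in $\lambda=\int\mu_{R,f}\,\lambda(df)$ identifies $\lambda$, by dominated convergence.
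\end{proof}

\section{The a priori estimate}\label{sec:apriori}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
We use the notation of \eqref{eq:h}, and assume that $R$ is so large that $N\le2R^2$. It suffices to show that $\|h\|\le R^{20}$ with probability tending to one.

\emph{The energy.} Put $T=R^4$. If all zeros of $q$ lie in $D_R$, then $|\log(q/P)|\le4NR/|z|$ for $|z|\ge T$, and so $|\rho|\le1$ there. The Schwarz lemma gives
\[
|c_2|\le T^2,\qquad |\rho|\le(T/|z|)^2,\qquad |\rho-c_2z^{-2}|\le2(T/|z|)^3\qquad\text{for }|z|\ge T .
\]
We split the integrals that define the norms at $|z|=T$. In the outer part we use
\[
h=\rho f,\qquad h_3=(\rho-c_2z^{-2})f+c_2\big(f(0)+f'(0)z\big)/z^2 .
\]
This yields $\|h\|^2\le CT^3\|h\|_*^2+CT^4$ and $\|h_3\|_{3/2}\le CT^{7/2}(1+\|h\|)$. With \eqref{eq:Eformula} we obtain
\begin{equation}\label{eq:Ebounds}
\|h\|\le CR^8(1+\|h\|_*),\qquad \big|\cE(qG,f)-\|h\|^2\big|\le CR^{14}(1+\|h\|).
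\end{equation}

\emph{The partition function.} Let $G_1=G/\sup_{D_R}|G|$ and $\Delta(\zeta)=\prod_{i<j}(\zeta_i-\zeta_j)$. In the coordinates $\zeta_1,\dots,\zeta_{N-1}$ on the hyperplane $\sum\zeta_i=\sum_{i\le N}z_i$, the zeros of $q$ have density
\begin{equation}\label{eq:unnormalized}
\frac1{Z_1}\,|\Delta(\zeta)|^2\prod_{i=1}^N|G_1(\zeta_i)|^2\,e^{-\cE(qG,f)},\qquad \zeta\in D_R^N .
\end{equation}
By \eqref{eq:growth}, at least a fifth of the points $z_1,\dots,z_N$ lie in $D_{R/2}$. So their mean $z_*$ satisfies $|z_*|\le9R/10$. Put $\tau=R^{-2}$ and $\zeta_i^0=z_i+\tau(z_*-z_i)/R$. Let $A$ be the polydisc given by $|\zeta_i-\zeta_i^0|<\tau/(20N)$ for $i<N$. On $A$ we have
\[
|\zeta_i|\le R-\tau/20,\qquad |\zeta_i-z_i|\le3\tau,\qquad i=1,\dots,N .
\]
We estimate the three factors of \eqref{eq:unnormalized} on $A$.

By \eqref{eq:divide}, moving one zero of an entire function by at most $3\tau$ multiplies its norm $\|\cdot\|_*$ by at most $1+3C_0\tau$. Since $N\tau\le2$, we get $\|h\|_*\le C$. Hence $\cE(qG,f)\le CR^{22}$ by \eqref{eq:Ebounds}.

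Next, $\sup_{D_R}|G|\le R^{-N}\max_{|z|=2R}|f|\le R^{-N}e^{CR^2}$, and $|G(0)|\ge R^{-N}/C$. The function $-\log|G_1|$ is thus harmonic and non-negative on $D_R$, and it is at most $CR^2$ at the origin. By Harnack's inequality it is at most $CR^5$ at each $\zeta_i$.

Finally, $\Delta$ is a polynomial in $\zeta_1,\dots,\zeta_{N-1}$ whose homogeneous part of top degree $N(N-1)/2$ is non-zero and has integer coefficients. So one of its Taylor coefficients at $\zeta^0$ has modulus at least one. Orthogonality of monomials on $A$ gives $\int_A|\Delta|^2\ge e^{-CR^5}$.

Together these estimates give $Z_1\ge e^{-CR^{22}}$.

\emph{Conclusion.} If $\|h\|>R^{20}$, then $\cE(qG,f)\ge R^{40}/2$ by \eqref{eq:Ebounds}. We also have $|\Delta|^2\le(2R)^{N^2}$ and $|G_1|\le1$, and the domain of integration has volume at most $(\pi R^2)^N$. Therefore
\[
\mathbb P\big(\|h\|>R^{20}\big)\le\exp\big(CR^{22}-R^{40}/2\big),
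\]
which tends to zero.
\end{proof}

\end{document}
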